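\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,esint}
\usepackage[margin=1in]{geometry}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\1{\mathbf{1}}
\newcommand\bo{\overline{\omega}}
\newcommand\tw{\widetilde{\omega}}
\newcommand\tu{\widetilde{u}}
\newcommand\ee{\mathsf{e}}
\newcommand\pp{\mathfrak{p}}
\newcommand\Arg{\operatorname{Arg}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title[Rigidity and filamentation near the Gaussian vortex]{Rigidity and filamentation near the Gaussian vortex for the two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar Euler equations near the Gaussian vortex, and more generally near smooth uniformly log-concave radial vortices. We prove that every small smooth perturbation is either radial about some point, or has a vorticity gradient which is unbounded in time in every $L^p$. No symmetry and no genericity is assumed. Hence a whole neighborhood of the vortex is free of non radial rotating, periodic and quasi-periodic solutions. Unless angular momentum escapes to infinity, the gradient grows at least linearly in $L^2$ and the solution has no uniform limit point.
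\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to decide whether an ordered non radial motion can persist close to a smooth bell-shaped vortex. We work with the Euler equations in the whole plane,
\begin{equation}\label{Euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\frac{x^\perp}{2\pi|x|^2}*\omega,\qquad \omega(0)=\omega_0 .
\end{equation}
Every radial vorticity is stationary, and many of them are surrounded by non radial solutions that never lose their structure. Burbea \cite{Bu} obtained rotating patches from the disc. Castro, C\'ordoba and G\'omez-Serrano \cite{CCG} constructed smooth rotating vortices with a thin edge. Garc\'ia, Hmidi and Soler \cite{GHS} found non uniform rotating vortices near truncated quadratic profiles, and Garc\'ia, Hmidi and Mateu \cite{GHM} treated truncated monotone profiles. Quasi-periodic motions are also known, see for instance \cite{BHM,CF}. In these examples the vorticity is constant on large regions.

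A different behavior is expected when the vorticity decreases strictly up to infinity, the model being the Gaussian, or Lamb--Oseen, vortex $e^{-|x|^2/2}$. Since the simulations of Melander, McWilliams and Zabusky \cite{MMZ}, it is believed that a non radial disturbance of such a vortex is wound into ever thinner filaments. Bedrossian, Coti Zelati and Vicol \cite{BCV} proved this for the linearized equations. Nonlinear relaxation is known for Gevrey perturbations of shear flows, starting with \cite{BM}, and of a point vortex \cite{IJ}. To our knowledge it is open for smooth vortices.

Two kinds of partial information are available. Rigidity theorems exclude special motions, namely rigid rotations with certain angular velocities \cite{GPSY,FWXZ} or, near the Couette flow, regular traveling waves \cite{LZ}. On the other side, growth of the vorticity gradient is known for certain open or generic sets of data, see Drivas, Elgindi and Jeong \cite{DEJ}, Jeong, Yao and Zhou \cite{JYZ}, and Alazard and Said \cite{AS}. Generic results leave room for exceptional solutions, and the ordered structures above are precisely of this exceptional kind.

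We show that near the Gaussian vortex there is no exception at all. Denote by $\omega_0^*$ the symmetric decreasing rearrangement of $\omega_0$. After a translation and a rescaling of time we may assume that
\begin{equation}\label{normal}
\max\omega_0=1,\qquad \int_{\R^2}x\,\omega_0\,dx=0 .
\end{equation}
We measure the distance to radial symmetry by the excess of angular momentum
$$
P\triangleq\frac1{4\pi}\int_{\R^2}|x|^2(\omega_0-\omega_0^*)\,dx\geq0 .
$$
Our main result is the following.

\begin{theorem}\label{main}
For every $K\ge1$ there exist $k\geq3$ and $\varepsilon>0$ with the following property. Let $\omega_0=e^{-V}$ satisfy \eqref{normal} and
$$
K^{-1}\mathrm{Id}\le\nabla^2V\le K\,\mathrm{Id},\qquad |\nabla^jV|\le K\quad(3\le j\le k),\qquad P\le\varepsilon .
$$
If $\omega_0$ is not radial, then the solution of \eqref{Euler} satisfies the following assertions.
\begin{enumerate}
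\item For every $p\in[1,\infty]$ we have $\ \sup_{t\ge0}\|\nabla\omega(t)\|_{L^p}=\infty$.
\item Assume that no angular momentum escapes to infinity, that is,
\begin{equation}\label{T}
\lim_{R\to\infty}\ \sup_{t\ge0}\int_{|x|>R}|x|^2\omega(t,x)\,dx=0 .
\end{equation}
Then, for every $\gamma\in(0,1)$,
$$
\liminf_{t\to\infty}\frac{\|\nabla\omega(t)\|_{L^2}}{t}>0,\qquad \liminf_{t\to\infty}\frac{\|\omega(t)\|_{\mathscr C^{\gamma}}}{t^\gamma}>0,
$$
and no sequence $\omega(t_n)$ with $t_n\to\infty$ converges uniformly.
\item The orbit $\{\omega(t):t\geq 0\}$ is not relatively compact in $L^\infty\cap L^1(|x|^2dx)$.
\end{enumerate}
\end{theorem}

Some comments are in order.
\begin{itemize}
\item The theorem covers every $e^{-V}$ with $\|\nabla^2V-\mathrm{Id}\|_{\mathscr C^{k}}$ small. Indeed, the normalized datum then lies between two nearby Gaussians, so $P$ is small. Examples are $(1+\varphi)e^{-|x|^2/2}$ with $\varphi$ small in $\mathscr C^{k+2}$, and all slightly elliptical Gaussians.
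\item In this neighborhood, a solution is radial as soon as it rotates with any angular velocity, is periodic up to a rotation, or is almost periodic with values in some $W^{1,p}$. All smallness assumptions bear on the initial datum.
\item Closeness in $L^\infty$ alone would not suffice. As observed in \cite{CL}, the rotating vortices of \cite{GHM} come uniformly close to strictly monotone vortices.
\item Conjectures of Yudovich and \v Sver\'ak predict a generic loss of smoothness and of compactness, see \cite{DE}. Assertions (1) and (3) are local statements of this type in which the exceptional set is determined exactly.
\item We prove neither weak convergence to a radial state nor loss of compactness in $L^2$. We do not know whether \eqref{T} can fail. It is not assumed in (1) and (3).
\end{itemize}

Let us describe the strategy. We label each particle by the area enclosed by its vorticity contour, and we call a pair of particles inverted when the one with the smaller label is farther from the origin. The angular velocity decreases outwards, so inverted pairs all overtake each other in the same direction. If the contours stay short, the total number of these overtakings must be small for topological reasons. Section \ref{Swind} turns this remark into a virial identity. Its error terms involve the velocity perturbation, which is damped in time average by Section \ref{Sdamp}. On the other hand, conservation of angular momentum and energy forces inverted pairs to be present at all times.

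The main difficulty is the absence of a fixed material center. Over infinite times, any particle of the core may travel arbitrarily far and carry angular momentum with it, and these excursions can cancel in the winding numbers of pairs. We control them in Section \ref{Sbraid} with a non-commutative invariant of three trajectories.

We finally indicate the origin of the tools. Stability through the angular momentum goes back to Marchioro and Pulvirenti \cite{MP}. The substitution used in the Rayleigh equation is of Howard's type \cite{Ho}. The average winding of pairs is Fathi's description of the Calabi invariant, see \cite{GG1}. Averaged windings were used to produce filamentation in \cite{DEJ}, which is the closest work in method. Averaging a quasimorphism over braided trajectories is an idea of Gambaudo and Ghys \cite{GG2}, and our quasimorphism is of the kind introduced by Brooks \cite{Br} and Rolli \cite{Ro}. The general scheme was inspired by Birkhoff's theorem on invariant curves of twist maps and by Hopf-type rigidity \cite{Bi}.

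\section{Preliminaries and statement of the problem}

In this section we introduce a class of data larger than that of Theorem \ref{main}, together with two conserved quantities and the estimates they imply.

\subsection{Admissible vortices}
We use the polar angle $\theta$ and
$$
s\triangleq\tfrac12|x|^2,\qquad d\mu\triangleq\frac{dx}{2\pi}=\frac{ds\,d\theta}{2\pi},
$$
so that $\mu\{s<a\}=a$. The norm of $L^p(\mu)$ is written $\|\cdot\|_p$.

\begin{definition}
A positive function $\omega_0\in\mathscr C^1(\R^2)$ is $K$-admissible if it satisfies \eqref{normal}, tends to zero at infinity, has a bounded gradient, a finite second moment and a single critical point, and if $\omega_0^*=\bo(s)$ with $\bo\in\mathscr C^1([0,\infty))$, where $-\bo'/\bo$ takes values in $[K^{-1},K]$ and is $\frac12$-H\"older with constant $K$.
\end{definition}

From now on $\omega_0$ is $K$-admissible, and $P>0$ is smaller than a constant depending on $K$. Unless otherwise stated, $c$, $C$ and implicit constants depend only on $K$. The solution is global and classical. It conserves the first moments, the angular momentum and the energy $\iint\log|x-y|\,\omega(x)\omega(y)$, see \cite{MB}.

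Set $B\triangleq-\bo'$. The angular velocity of $\bo$ is $\Omega(s)\triangleq\frac12\int_0^1\bo(s\sigma)d\sigma$. Since $e^{-Ks}\lesssim B\lesssim e^{-s/K}$, we have
\begin{equation}\label{twist}
\Omega\approx\frac1{1+s},\qquad -\Omega'\approx\frac1{(1+s)^2},\qquad \Omega(s)-\Omega(s')\approx\frac{s'-s}{(1+s)(1+s')}\quad(s<s').
\end{equation}
The \emph{label} $\eta(t,x)$ is defined by $\omega=\bo(\eta)$. It is transported by the flow, and $D_a(t)\triangleq\{\eta(t)<a\}$ is a $\mathscr C^1$ Jordan domain of measure $a$. We put $\tw\triangleq\omega-\bo(s)$, $\widetilde\psi\triangleq\Delta^{-1}\tw$ and $\tu\triangleq\nabla^\perp\widetilde\psi$. Along a trajectory,
\begin{equation}\label{traj}
\dot s=x\cdot\tu,\qquad \dot\theta=\Omega(s)+v,\qquad |v|\le|\tu|/|x| .
\end{equation}

\subsection{Conserved quantities}
Define
$$
X(\sigma,a)\triangleq\min(\sigma,a)-\mu\{s<\sigma,\ \eta<a\}=
\begin{cases}\mu\{\eta<a,\ s>\sigma\},&a\le\sigma,\\ \mu\{\eta>a,\ s<\sigma\},&a\ge\sigma.\end{cases}
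$$
Thus a particle is counted in $X(\sigma,a)$ when $(\sigma,a)$ belongs to the triangle
$$
\mathcal T(s,\eta)\triangleq\{\eta<a\le\sigma<s\}\cup\{s<\sigma< a<\eta\}.
$$
Since $\omega=\int_0^\infty B(a)\1_{\eta<a}\,da$, we have
\begin{equation}\label{M}
M(\sigma)\triangleq\int_{s>\sigma}\tw\,d\mu=\int_0^\infty B(a)X(\sigma,a)\,da\ge0 .
\end{equation}

\begin{lemma}\label{cons}
At every time,
$$
P=\int_0^\infty M\,d\sigma=\int\ee(s,\eta)\,d\mu,\qquad \ee(s,\eta)\triangleq\iint_{\mathcal T(s,\eta)}B(a)\,da\,d\sigma=\int_\eta^s\big(\bo(\eta)-\bo(\sigma)\big)d\sigma.
$$
The following quantity is also independent of time:
$$
P_\star\triangleq\int_0^\infty\big(\Omega(0)-\Omega(\sigma)\big)M(\sigma)\,d\sigma+\tfrac12\|\tu\|_2^2 .
$$
\end{lemma}

\begin{proof}
The first identities follow from $P=\int s\,\tw\,d\mu$ and Fubini's theorem. The stream function $\overline\psi(s)$ of $\bo$ satisfies $\overline\psi'=\Omega$. Conservation of energy therefore says that
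$$\int\big(\overline\psi+\tfrac12\widetilde\psi\big)\tw\,d\mu=\int_0^\infty\Omega M\,d\sigma-\tfrac12\|\tu\|_2^2$$
is constant. We subtract this from $\Omega(0)P$.
\end{proof}

We shall use three elementary lower bounds:
\begin{equation}\label{elow}
\begin{aligned}
\ee(s,\eta)&\gtrsim e^{c\min(s,\eta)}|\bo(\eta)-\bo(s)|^2,\\
\ee(s,\eta)&\gtrsim\min(|s-\eta|,1)^2&&\text{if }\min(s,\eta)\le400,\\
\ee(s,\eta)&\gtrsim\bo(\eta)\,s\min(s,1)&&\text{if }s\ge4\eta .
\end{aligned}
\end{equation}
The first two follow from the upper and lower bounds on $B$. The third follows from
\begin{equation}\label{esplit}
\ee(s,\eta)\ge\tfrac s2\big(\bo(\eta)-\bo(s/2)\big)+\ee(s,s/2)\qquad(\eta\le s/2).
\end{equation}

\subsection{Stability estimates}

\begin{lemma}\label{stab}
The following assertions hold at every time.
\begin{enumerate}
\item We have $\tw=\omega_1+\omega_2$ with $\|e^{2c_0s}\omega_1\|_2\lesssim P^{1/2}$, $\|(1+s)\omega_2\|_1\lesssim P$ and $|\omega_2|\le1$, for some $c_0=c_0(K)>0$.
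\item We have $|\tu|\le\delta/(1+|x|)$ with $\delta\triangleq CP^{1/4}$. Moreover, for $|x|\geq1$,
$$|x||\tu(x)|\lesssim|x|^{-2}+\sup_{|y|>|x|/2}|\tw(y)|^{1/2}.$$
\item For $R\ge1$ we have $\int_{|x|>R}|x|^2|\tu|^2d\mu\lesssim P/R$ and $\int_{R<|x|<2R}|x||\tu|\,d\mu\lesssim1$.
\item The velocity $\tu_{\rm rad}$ induced by the circular mean of $\tw$ satisfies $\|\tu_{\rm rad}\|_2^2\lesssim P^{4/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf(1)} By \eqref{elow} and \eqref{esplit}, $|\tw|\lesssim e^{-cs}\ee^{1/2}+\ee/(1+s)$. We split $\tw$ according to which term is larger.

{\bf(2)} We have $\|\tu\|_\infty\lesssim(\|\tw\|_1\|\tw\|_\infty)^{1/2}\lesssim P^{1/4}$. The mass and the first moments of $\tw$ vanish. Hence the complex identity $\frac1{x-y}=\frac1x+\frac y{x^2}+\frac{y^2}{x^2(x-y)}$ gives
\begin{equation}\label{BS}
|x|^2|\tu(x)|\lesssim\int\frac{|y|^2|\tw(y)|}{|x-y|}\,dy,\qquad\text{where }\ \||y|^2\tw\|_1\lesssim P^{1/2}.
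\end{equation}
For $|x|\ge1$, separating the region $|x-y|<|x|/2$ yields
$$|x||\tu|\lesssim P^{1/2}|x|^{-2}+P^{1/4}\sup_{|y|>|x|/2}|\tw|^{1/2}.$$

{\bf(3)} The second bound follows by integrating \eqref{BS}. For the first, let $R<|x|<2R$. The points with $|y|\notin[R/2,4R]$ contribute $O(P^{1/2}/R)$ to \eqref{BS}. On the remaining ring, (1) gives $\||y|^2\tw\|_{8/7}\lesssim R^{1/4}P^{1/2}$. The norm of $1/|x|$ in $L^{8/5}(|x|<6R)$ is $CR^{1/4}$. By Young's inequality, $\int_{R<|x|<2R}|x|^4|\tu|^2\lesssim PR$, and we sum over dyadic rings.

{\bf(4)} We have $|\tu_{\rm rad}|^2=M(s)^2/(2s)$ and $M(s)\lesssim(sP)^{1/2}$. We split the integral at $s=P^{1/3}$ and use $\int M=P$.
\end{proof}

\subsection{The rigidity statement}
For $0<a<a'$, let $\ell_t(a,a')$ be the infimum of $\int_\Gamma(1+|x|)|dx|$ over the $\mathscr C^1$ Jordan curves $\Gamma\subset\{a<\eta(t)<a'\}$ that surround $D_a(t)$. The absence of linear filamentation is expressed by the hypothesis
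\begin{equation}\label{H}
\text{there is a sequence $T_n\to\infty$ such that $\ell_{T_n}(a,a')=o(T_n)$ for all $0<a<a'$.}
\end{equation}
We then write $\langle Z\rangle_n\triangleq T_n^{-1}\int_0^{T_n}Z\,dt$ and $\langle Z\rangle\triangleq\limsup_n\langle Z\rangle_n$.

\begin{theorem}\label{rigid}
There exist $\varepsilon,\beta>0$, depending only on $K$, with the following property. If $\omega_0$ is $K$-admissible, $0<P\le\varepsilon$, and the solution satisfies \eqref{T} and \eqref{H}, then $P_\star\le P^{1+\beta}$.
\end{theorem}

The conclusion says that the initial perturbation is concentrated in a tiny disc around the origin. We shall see that smoothness forbids this.

\section{Linearized operator and damping in the mean}\label{Sdamp}

The aim of this section is to show that the time average of
$$U(t)\triangleq\int(1+s)|\tu|^2d\mu$$
is much smaller than $P$. Neither \eqref{T} nor \eqref{H} is needed here. For functions $w$ with zero circular means, the Poincar\'e inequality on circles gives
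\begin{equation}\label{hardy}
\||x|^{-1}\Delta^{-1}w\|_2\le\|\nabla\Delta^{-1}w\|_2\le\||x|w\|_2 .
\end{equation}

\subsection{Spectral study}
We first quantify the absence of neutral modes. For small $h>0$ we use the Hilbert norm
$$
\|w\|_{(h)}^2\triangleq\big\|\min(e^{c_0s},h^{-10})\,w\big\|_2^2+h^{-2}\Big|\int x\,w\,d\mu\Big|^2 .
$$

\begin{proposition}\label{spec}
There is $\beta_0=\beta_0(K)>0$ such that the following holds for all small $h$. Let $m\neq0$ be an integer, $\xi\in\R$, and let $w=w(r)e^{im\theta}$ be supported in $r=|x|\le1/h$. Then $\psi=\Delta^{-1}w$ satisfies
$$
\|\nabla\psi\|_2\lesssim h^{\beta_0}\|w\|_{(h)}+h^{-100}\|Z\|_2,\qquad Z\triangleq(\Omega-\xi)w+B\psi .
$$
\end{proposition}

\begin{proof}
By \eqref{hardy} we may assume that $\|w\|_{(h)}=1$ and $\|Z\|_2\le h^{100}$. We may also assume $m\geq1$. In this proof all functions are regarded as functions of $r$, and primes denote $d/dr$. Thus $-\Omega'\approx r/(1+r)^4$ and $(r^3\Omega')'=-r^3B$.

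\medskip\noindent
$\bullet$ {\bf Case $m=1$.} Write $\psi=r\varphi$. Then $r^3\varphi'=I(r)\triangleq\int_0^r\rho^2w\,d\rho$ and $\|\nabla\psi\|_2^2=\int r^{-3}|I|^2dr$. The function $W\triangleq r^3[(\Omega-\xi)\varphi'-\Omega'\varphi]$ satisfies $W'=r^2Z$, so $|W|\lesssim h^{100}r^2$. Put $q\triangleq I/(r^3\Omega')$. Where $\Omega\ne\xi$,
$$
\Big(\frac{\varphi}{\Omega-\xi}\Big)'=\frac{W}{r^3(\Omega-\xi)^2},\qquad q-\frac{\varphi}{\Omega-\xi}=\frac{W}{r^3\Omega'(\Omega-\xi)} .
$$
Hence $q$ has oscillation $O(h)$ on each of the at most two subintervals of $[h,1/h]$ where $|\Omega-\xi|\ge h^{20}$. The remaining subinterval has length $O(h^{17})$, and there $q$ is $\frac12$-H\"older with constant $O(h^{-4})$. Since $|I(1/h)|\lesssim h$, we get $|q|\lesssim h$ on $[h,1/h]$. So $|I|\lesssim h\min(r^4,1)$ for $r\ge h$, while $|I|\lesssim r^2$ for $r\le h$. This gives $\|\nabla\psi\|_2\lesssim h$.

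\medskip\noindent
$\bullet$ {\bf Case $m\ge2$.} The representation
\begin{equation}\label{green}
\psi(r)=-\frac1{2m}\int_0^\infty\min\Big(\frac r\rho,\frac\rho r\Big)^mw(\rho)\,\rho\,d\rho
\end{equation}
gives $|\psi'|\lesssim1$ and $|\psi|\lesssim\min(r,1)$. The function $y=r(\Omega-\xi)$ solves $y''+y'/r-y/r^2=-rB$. Therefore, for $\varphi$ compactly supported in $\{y\ne0\}$,
$$
\int\Big(|\varphi'|^2+\frac{|\varphi|^2}{r^2}-\frac{B|\varphi|^2}{\Omega-\xi}\Big)r\,dr=\int y^2\big|(\varphi/y)'\big|^2r\,dr\ge0 .
$$
We take $\varphi=\chi\psi$ with a real cutoff $\chi$ and use the equation for $\psi$. This yields
\begin{equation}\label{ims}
3\int\chi^2|\psi|^2\frac{dr}r\le\int|\chi'|^2|\psi|^2r\,dr+\int\frac{\chi^2|\psi||Z|}{|\Omega-\xi|}\,r\,dr .
\end{equation}
Define $R$ by $8KR^2=\log(1/h)$, so that $B\gtrsim h$ on $[0,4R]$. With $\chi_0(\tau)=\min((\tau-1)_+,1)$, choose
$$\chi=\chi_0(r/h)\,\big(1-\chi_0(r/R)\big)\,\chi_0\big(|\Omega-\xi|/h^5\big).$$

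The critical layer $\{h\le r\le2R,\ |\Omega-\xi|\le2h^5\}$ has length $O(h^4)$. If it is not empty, it lies within $O(h^4)$ of a point where $\Omega=\xi$. On the interval of length $h^{100}$ centered at that point, $B\psi=Z-(\Omega-\xi)w$ has norm $O(h^{100})$ in $L^2(r\,dr)$. So $|\psi|\le h^4$ somewhere on this interval, and hence $|\psi|\lesssim h^4$ on the whole layer. The layer thus contributes $O(h^2R)$ to the first integral on the right of \eqref{ims}, and the interval $[h,2h]$ contributes a further $O(h^2)$. The last integral is $O(h)$. We obtain, with an absolute constant $C_0$,
$$
E\triangleq\int\chi^2|\psi|^2\frac{dr}r\le C_0\sup_{[R,2R]}|\psi|^2+Ch .
$$
Let $A$ be a large absolute constant, and let $\tau_0$ be the $L^1$ norm of $w$ on $\{r>R/A\}$. Then $\tau_0\lesssim h^{c/A^2}$. For $\rho\in[R/A,2R/A]$ and $r\ge R$, formula \eqref{green} gives $|\psi(r)|\le(2/A)^2|\psi(\rho)|+\tau_0$. Averaging over the $\rho$ outside the layer, we find $\sup_{[R,2R]}|\psi|^2\le C_1A^{-4}E+2\tau_0^2$ with $C_1$ absolute. We fix $A$ so large that $E\lesssim h+\tau_0^2$.

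The same bound holds for $\int_0^R|\psi|^2dr/r$, since the parts of $[0,R]$ where $\chi\neq1$ contribute $O(h^2)$. Finally,
$$
\|\nabla\psi\|_2^2\le\int|\psi||w|\,r\,dr\lesssim R\,(h+\tau_0^2)^{1/2}+\tau_0,
$$
which is bounded by a positive power of $h$.
\end{proof}

\subsection{Application to the nonlinear problem}

\begin{proposition}\label{damp}
There is $\beta_1=\beta_1(K)>0$ such that
$$\limsup_{T\to\infty}\frac1T\int_0^TU\,dt\lesssim P^{1+\beta_1}.$$
\end{proposition}

\begin{proof}
The perturbation solves $\partial_t\tw+\partial_\theta(\Omega\tw+B\widetilde\psi)=-\operatorname{div}(\tu\,\tw)$. Let $\omega^\sharp$ be obtained from $\tw$ by removing the circular mean and convolving with a radial mollifier of width $d=P^{1/8}$. Put $h=P^{1/3200}$ and $w=\omega^\sharp\1_{|x|<1/h}$. Lemma \ref{stab}--(1) and $\int x\,\omega^\sharp d\mu=0$ give
$$
\|w\|_{(h)}\lesssim P^{1/2},\qquad\||x|(\omega^\sharp-w)\|_2\lesssim P/d .
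$$
By \eqref{hardy}, it follows that
\begin{equation}\label{approx}
\|\tu-\tu_{\rm rad}-\nabla^\perp\Delta^{-1}w\|_2\lesssim dP^{1/2}+P/d\lesssim P^{5/8}.
\end{equation}

The operations defining $w$ commute with $\partial_\theta$. The mollified nonlinear term is $O(\delta P^{1/2}/d)$ in $L^2$. The commutators of the mollifier with $\Omega$ and $B$ produce errors $O(d^{1/2}P^{1/2})$ in $L^2$. Here we use \eqref{hardy} and the fact that, over a distance $d$, the function $\Omega$ varies by $O(d)$ and $B$ by $O(d^{1/2}e^{-cs})$. By \eqref{hardy} again, the truncation changes the term containing $B$ by $O(P/d)$. Thus
$$
\partial_tw+\partial_\theta\big(\Omega w+B\Delta^{-1}w\big)=Z_1+\partial_\theta Z_2,\qquad\|Z_1\|_2+\|Z_2\|_2\lesssim P^{\frac12+\frac1{16}} .
$$
Multiply by $\zeta(t/T)$, where $\zeta\in\mathscr C_c^\infty(\R)$ equals $1$ on $[0,1]$, and take the Fourier transform in $(t,\theta)$. At the frequency $(\tau,m)$ we apply Proposition \ref{spec} with $\xi=-\tau/m$. Plancherel's theorem gives
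$$
\frac1T\int_0^T\|\nabla\Delta^{-1}w\|_2^2\,dt\lesssim h^{2\beta_0}P+h^{-200}\big(P^{9/8}+PT^{-2}\big).
$$
With \eqref{approx} and Lemma \ref{stab}--(4), the upper time average of $\|\tu\|_2^2$ is $O(P^{1+c})$. Lemma \ref{stab}--(3) gives $U\lesssim R^2\|\tu\|_2^2+P/R$, and we take $R=P^{-c/3}$.
\end{proof}

We now fix the parameters
\begin{equation}\label{param}
b\triangleq P^{\min(\beta_1/4,\,1/200)},\qquad a_0\triangleq b^6,\qquad\lambda\triangleq b^{-10}.
\end{equation}
Then $\delta\le b^{30}$ and $\langle U\rangle\lesssim b^4P$.

\section{Dynamical system and braiding of the orbits}\label{Sbraid}

Here we estimate the excursions of particles far from the circle $s=\eta$. All angles between particles are measured in the coordinate
$$z\triangleq s\,e^{i\theta}\in\C,$$
which is a homeomorphism of the plane. By \eqref{traj} and Lemma \ref{stab},
\begin{equation}\label{zdot}
|\dot s|\le\delta,\qquad|v|\le\frac{\delta}{|x|(1+|x|)},\qquad|\dot z-i\Omega(s)z|\lesssim\delta\min(1,\sqrt s).
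\end{equation}
The coordinates and label of a second particle $x'$ are written $s',\theta',z',\eta'$.

\subsection{Winding of two particles}
Define
$$
\Lambda(x,x')\triangleq\frac d{dt}\arg(z-z'),\qquad\kappa(x,x')\triangleq\frac{\min\big(1,\sqrt{\max(s,s')}\big)}{|z-z'|}.
$$

\begin{lemma}\label{kernel}
The following estimates hold.
\begin{enumerate}
\item $|\Lambda(x,x')-\Omega(s')|\lesssim\dfrac{\min(s,1)}{1+s'}+\delta\kappa(x,x')$.
\item $\int_E\kappa(x,x')\,d\mu(x)\lesssim\big(\mu(E)/(1+s')\big)^{1/2}$ for every measurable set $E$.
\item If $\nu$ is a probability measure with $\nu\lesssim a_0^{-1}\mu$ and $\int s\,d\nu\lesssim1$, then $\int\kappa(x,x')\,d\nu(x)\lesssim a_0^{-1/2}/(1+s')$.
\item For a $\mathscr C^1$ curve $\Gamma$ of Euclidean length $|\Gamma|$, we have $\int_E\int_\Gamma\frac{|dz|}{|z-z'|}\,d\mu(x')\lesssim\mu(E)^{1/2}|\Gamma|$.
\end{enumerate}
\end{lemma}

\begin{proof}
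{\bf(1)} By \eqref{zdot}, $\Lambda=\Omega(s')+(\Omega(s)-\Omega(s'))\operatorname{Re}\frac z{z-z'}+O(\delta\kappa)$. We use \eqref{twist} and $|s-s'|\le|z-z'|$.

{\bf(2)} Where $|z-z'|<s'/2$, the measure $\mu$ is comparable to $1/s'$ times the area in $z$. This region contributes at most $C\min(1,\sqrt{s'})(\mu(E)/s')^{1/2}$. Elsewhere $\kappa\lesssim s^{-1/2}(1+s')^{-1/2}$, and $\int_Es^{-1/2}d\mu\le2\mu(E)^{1/2}$.

{\bf(3)} By (2) and the layer cake formula, a part of $\nu$ of mass $\mathsf m$ contributes at most $C(\mathsf m/(a_0(1+s')))^{1/2}$. This settles the case $s'\le2$. If $s'>2$, the region $s>s'/2$ has mass $O(1/s')$, and $\kappa\le2/s'$ on its complement.

{\bf(4)} We have $|dz|\le|x||dx|$, so $|dz|/|z-z'|\lesssim(1+|x|)\kappa\,|dx|$. We apply (2) with $x$ and $x'$ exchanged.
\end{proof}

The role of the center will be played by the core particles, with law $d\nu_0\triangleq a_0^{-1}\1_{\eta<a_0}d\mu$. Put $\Pi_0(\sigma)\triangleq\nu_0\{s>\sigma\}$. By the third bound in \eqref{elow},
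\begin{equation}\label{core}
\int s\,d\nu_0\lesssim a_0+\frac P{a_0^2}\lesssim a_0,\qquad\int_{10^{-3}b}^\infty\Pi_0\,d\sigma\le\int_{s>10^{-3}b}s\,d\nu_0\lesssim\frac P{a_0b}.
\end{equation}
Fix a smooth function $0\le\chi\le1$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. With $\Arg$ the principal argument, set
$$
\phi_0(x,x')\triangleq\chi(s/s')\Arg(1-z/z'),\qquad\varsigma(x')\triangleq\int\chi(s/s')\,d\nu_0(x).
$$
Note that $1-\Pi_0(s'/4)\le\varsigma\le\min(1,s'/a_0)$.

\begin{lemma}\label{center}
We have $\int(\Lambda-\dot\phi_0)(x,x')\,d\nu_0(x)=(\Omega+\varsigma v+\mathcal R)(x')$, where
$$
|\mathcal R(x')|\lesssim\int_{s\ge s'/4}\Big(\frac{\min(s,1)}{1+s'}+\delta\kappa(x,x')\Big)d\nu_0(x).
$$
Moreover $|\mathcal R|+|\varsigma v|\lesssim a_0\,\Omega$.
\end{lemma}

\begin{proof}
We have $\Lambda-\dot\phi_0=\chi\dot\theta'+(1-\chi)\Lambda-\dot\chi\Arg(1-z/z')$, and $|\dot\chi|\lesssim\delta\kappa\1_{s\ge s'/4}$ by \eqref{zdot}. It remains to apply Lemma \ref{kernel} and \eqref{core}.
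\end{proof}

\subsection{Words of three particles}
A motion of three distinct points gives a path
$$
\zeta\triangleq\frac{z_2-z_3}{z_1-z_3}\in\C\setminus\{0,1\}.
$$
The points are aligned with $z_3$, $z_2$ or $z_1$ in the middle when $\zeta$ lies in $(-\infty,0)$, $(0,1)$ or $(1,\infty)$, respectively. We close the path by joining its ends to the base point $i$. An end with $\operatorname{Im}\zeta\ge0$ is joined through the upper half-plane, and any other end through a single crossing of $(0,1)$.

This gives a word in the free group generated by the counterclockwise loops $\mathsf a$ and $\mathsf b$ around $0$ and $1$. Its letters record the crossings of $(-\infty,0)$ and $(1,\infty)$, and concatenation of motions multiplies the words. If $\mathsf a^{n_1},\mathsf a^{n_2},\dots$ are the maximal powers of $\mathsf a$ in the reduced word, we define
$$
\Phi\triangleq\sum_j(n_j-\operatorname{sgn}n_j).
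$$
We say that a point is \emph{outermost} if its value of $s$ is strictly the largest of the three during the whole motion. The increment of a quantity during the motion is denoted by $[\,\cdot\,]$.

\begin{lemma}\label{words}
For piecewise $\mathscr C^1$ motions the following assertions hold.
\begin{enumerate}
\item Under the concatenation of two motions, $\Phi$ is additive up to an error at most $1$.
\item If $x_2$ or $x_3$ is outermost, then $\Phi=0$.
\item If $s_2<s_3<s_1$ throughout, then $2\pi\Phi=[\theta_3-\theta_1]+O(1)$.
\item $|\Phi|$ is at most $1$ plus the total variation of $\arg\zeta$.
\item Let the points follow the flow on $[0,T]$, with $\eta_1,\eta_2\le a<a'<\eta_3$. For $t=0,T$, let $\Gamma_t$ be a curve as in the definition of $\ell_t(a,a')$. Then
$$|\Phi|\lesssim1+\sum_{t=0,T}\int_{\Gamma_t}\frac{|dz|}{|z-z_3(t)|}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf(1)} In a product of reduced words, the powers that cancel completely have opposite contributions. After these cancellations, at most one pair of powers merges.

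{\bf(2)} An outermost point is never in the middle. If $\zeta$ avoids $(-\infty,0)$, the word is a power of $\mathsf b$. If $\zeta$ avoids $(0,1)$, the downward letters $\mathsf a,\mathsf b^{-1}$ alternate with the upward letters $\mathsf a^{-1},\mathsf b$. Reduction preserves this alternation, so every $n_j$ is $\pm1$.

{\bf(3)} Now $\zeta$ avoids $(1,\infty)$. The word is $\mathsf a^n$, with $2\pi n=[\arg\zeta]+O(1)=[\theta_3-\theta_1]+O(1)$.

{\bf(4)} Cut the path at its alternate hitting times of $(-\infty,0)$ and $(0,1)$. Each piece avoids one of these intervals, except at its last point, and has $\Phi=0$ as in (2). Between two consecutive cuts, $\arg\zeta$ changes by at least $\pi$. We conclude by (1).

{\bf(5)} Take a particle $y$ inside $\Gamma_0$ and $\Gamma_T$ at the respective times, and so close to $x_1$ that the motion of $(x_1,y,x_3)$ satisfies $|\zeta-1|<1/2$ on $[0,T]$. Its word is a power of $\mathsf b$. For $t=0,T$, join $y(t)$ to $x_2(t)$ by a path $\gamma_t$ that avoids $x_1(t)$ and consists of an arc of $\Gamma_t$ and two $z$-segments inside $\Gamma_t$. Let $\mathsf w_t$ be the word obtained by moving the second point along $\gamma_t$ while the others are frozen. By (4), $|\Phi(\mathsf w_t)|\le1+2\pi+\int_{\Gamma_t}|dz|/|z-z_3|$.

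The flow carries $\gamma_0$ to a path in $D_{a'}(T)\setminus\{x_1(T)\}$ with the same ends as $\gamma_T$. This punctured disc does not contain $x_3(T)$, and its fundamental group is generated by a small loop around $x_1(T)$. Hence the word of $(x_1,x_2,x_3)$ has the form $\mathsf w_0^{-1}\mathsf b^{\,j}\mathsf w_T$, and (1) gives the result.
\end{proof}

\subsection{Control of the excursions}
We call a particle \emph{displaced} when $s/\eta\notin[\frac12,2]$, and we set
$$
\pp(S)\triangleq\frac1S\int_{\{S<\eta<31S,\ \text{displaced}\}}\Big(1+\frac S{1+s}\Big)d\mu .
$$

\begin{proposition}\label{excur}
Assume \eqref{H}. Let $d\nu=\rho(\eta)d\mu$ be a probability measure supported in $\{\eta\le S\}$, with $\rho\lesssim a_0^{-1}$ and $\sup_t\int s\,d\nu\le\mathsf m\lesssim1$. Put $\Pi(\sigma)\triangleq\nu\{s>\sigma\}$. Then
$$
\min(S,1)^2\langle\Pi(101S)\rangle_n\lesssim\frac1\lambda\langle\Pi(7S)\rangle_n+\Big(\frac1\lambda+\frac{\mathsf m}S\Big)\langle\pp(S)\rangle_n+o(1).
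$$
The term $o(1)$ tends to zero as $n\to\infty$, uniformly in $\nu$ and locally uniformly in $S\in(0,\infty)$.
\end{proposition}

\begin{proof}
Choose three independent particles: $x_1$ with law $\nu$, $x_2$ uniformly in $\{S<\eta<2S\}$, and $x_3$ uniformly in $\{30S<\eta<31S\}$. We apply Lemma \ref{words}--(5) with $2S\le a<a'\le30S$, and then Lemma \ref{kernel}--(4). This shows that the motion on $[0,T_n]$ satisfies
\begin{equation}\label{upper}
\mathbb E|\Phi|=o(T_n).
\end{equation}
Finitely many pairs $(a,a')$ serve for all $S$ in a compact set, which gives the uniformity.

Divide $[0,T_n]$ into windows $I$ of equal length $\tau\in[\lambda S,2\lambda S]$. In a window, each $s_j$ moves by at most $\delta\tau\le S/\lambda$. Call the window active unless $x_3$ is outermost on it. Consecutive inactive windows can be merged, and the merged motion has $\Phi=0$. By Lemma \ref{words}--(1),
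\begin{equation}\label{lower}
\Phi\ge\sum_I\Psi_I,\qquad\Psi_I\triangleq(\Phi_I-2)\1_{I\text{ active}} .
\end{equation}
With $\kappa_{ij}=\kappa(x_i,x_j)$, Lemma \ref{words}--(4) and Lemma \ref{kernel}--(1) give the crude bound
\begin{equation}\label{crude}
|\Psi_I|\lesssim1+\int_I\Big(\frac1{1+s_3}+\delta\kappa_{13}+\delta\kappa_{23}\Big)dt .
\end{equation}
We bound $\mathbb E\Psi_I$ from below according to the positions at the start of $I$.

\medskip\noindent
$\bullet$ {\bf Case $s_j/\eta_j\in[\frac13,3]$ for $j=2,3$.} Then $s_2\le6S$ and $10S\le s_3\le93S$. If $s_1<s_3-2S/\lambda$, the window is inactive. Otherwise $s_1>7S$ on all of $I$, and there are two possibilities.

If $|s_1-s_3|\le2S/\lambda$, we use \eqref{crude}. Given $x_1$, this event has probability $O(1/\lambda)$. On it we have $\kappa_{23}\lesssim1/S$. The average of $\kappa_{13}$ over $x_3$ is $O(1/S)$ by Lemma \ref{kernel}--(2). The total loss is therefore at most $C\fint_I\Pi(7S)dt$.

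If $s_1>s_3+2S/\lambda$, then $s_2<s_3<s_1$ on $I$. By Lemma \ref{words}--(3) and \eqref{zdot},
$$
2\pi\Psi_I\ge\int_I\big(\Omega(s_3)-\Omega(s_1)\big)dt-C .
$$
The integral is nonnegative, and it is at least $c\lambda\min(S,1)^2$ if $s_1\ge100S$ at the start. This last situation occurs whenever, at some given time of $I$, we have $s_1>101S$ and neither $x_2$ nor $x_3$ is displaced. By independence and Markov's inequality, its probability is at least the value at that time of $\Pi(101S)-C\frac{\mathsf m}S\pp(S)$.

\medskip\noindent
$\bullet$ {\bf Remaining case.} One of $x_2,x_3$ is displaced on all of $I$. Let $w_j(t)$ equal $1+S/(1+s_j)$ if $x_j$ is displaced at time $t$, and $0$ otherwise. Then $\mathbb Ew_j\le\pp(S)$, and in the present case
$$
1\le w_2+w_3,\qquad\frac1{1+s_3}\le\frac{w_2+w_3}S .
$$
If $|s_2-s_3|>s_1+2S/\lambda$ at the start, then $x_2$ or $x_3$ is outermost and $\Psi_I\ge-2$. Otherwise $|s_2-s_3|\le s_1+5S/\lambda$ on $I$, and we use \eqref{crude}. Given one of $x_2,x_3$, this event has probability $O(\mathsf m/S+1/\lambda)$.

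By Lemma \ref{kernel}, the average of $\kappa_{13}$ over $x_1$ is at most $Ca_0^{-1/2}/(1+s_3)$. If $x_j$ is displaced, the average of $\kappa_{23}$ over the other particle is at most $Cw_j/S$. Since $\lambda\delta a_0^{-1/2}\le1$, the total loss in this case is at most $C(1+\lambda\mathsf m/S)\fint_I\pp(S)dt$.

\medskip
Altogether,
$$
\mathbb E\Psi_I\ge\fint_I\Big(c\lambda\min(S,1)^2\Pi(101S)-C\,\Pi(7S)-C\Big(1+\frac{\lambda\mathsf m}S\Big)\pp(S)\Big)dt .
$$
We sum over $I$ and compare with \eqref{upper} and \eqref{lower}.
\end{proof}

\section{Winding functional}\label{Swind}

This section is devoted to the virial identity. For $L\ge100$ define
$$
f(a)\triangleq(1-a/L)_+^2,\qquad F(a)\triangleq\int_0^af,\qquad g(a)\triangleq\min\big((a/b-1)_+,1\big),
$$
and the transported weights
$$
H(x,x')\triangleq f(\eta)g(\eta')\1_{\eta<\eta'},\qquad G(x')\triangleq\int H(x,x')\,d\mu(x)=F(\eta')g(\eta').
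$$
The rate at which inverted pairs overtake each other is
$$
Y_L\triangleq\iint_{s>s'}H(x,x')\big(\Omega(s')-\Omega(s)\big)\,d\mu(x)\,d\mu(x')\ge0 .
$$
Our goal is the following estimate, in which the constant does not depend on $L$.

\begin{proposition}\label{virial}
Under \eqref{H},
$$
\langle Y_L\rangle\lesssim bP+\Big\langle\int_{b/16}^\infty\min(1,L/\sigma)\,\Pi_0(\sigma)\,d\sigma\Big\rangle .
$$
\end{proposition}

\subsection{Definition and topological bound}
Let $o,x,x'$ be particles with $\eta_o,\eta<\eta'$. Denote by $A(o,x,x')$ the variation of $\arg(\cdot-z')$ along a path from $o$ to $x$ inside $D_{\eta'}(t)$. It does not depend on the path, and transporting the path shows that $\dot A=\Lambda(x,x')-\Lambda(o,x')$. Let $\phi(x,x')$ equal $\Arg(1-z/z')$ if $s<s'$, and $\Arg(1-z'/z)$ if $s>s'$. We set
$$
\mathcal W(t)\triangleq\iiint H(x,x')\big(A(o,x,x')-\phi(x,x')+\phi_0(o,x')\big)\,d\nu_0(o)\,d\mu(x)\,d\mu(x').
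$$
The integrand vanishes when $s'>4\sup_{D_L(t)}s$.

\begin{lemma}\label{small}
Under \eqref{H}, $\mathcal W(T_n)=o(T_n)$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $L$ and $b$. Put $\Theta(x,x')=\Arg(1-z/z')$. The functions $\Theta-\phi$ and $\Theta-\phi_0$ are bounded, odd in $\theta-\theta'$, and vanish for $s'>4s$. Hence their integrals in $x'$ vanish. Since $H$ and $G$ do not depend on $x'$ when $\eta'\ge L$, we obtain
$$
\mathcal W=2\pi\iiint H\,\mathsf n+O(1),\qquad2\pi\mathsf n\triangleq A-\Theta(x,x')+\Theta(o,x').
$$
The integer $\mathsf n$ counts algebraically the crossings of the path with the outward radial ray from $x'$.

Fix a small $\gamma>0$, and consider first the triples with $\eta'>\max(\eta_o,\eta)+2\gamma$. One of the finitely many rings $\{j\gamma<\eta<(j+1)\gamma\}$, $1\le j\le L/\gamma+1$, separates $o$ and $x$ from $x'$. Let $\Gamma$ be a curve surrounding $D_{j\gamma}$ in that ring. We can join $o$ to $x$ by two radial segments and an arc of $\Gamma$. So $|\mathsf n|$ is almost everywhere bounded by the number of points of $\Gamma$ on the ray. The integral of this number in $x'$ is $\frac1{2\pi}\int_\Gamma s|d\theta|\le\int_\Gamma|x||dx|$. By \eqref{H}, these triples contribute $o(T_n)$.

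The other triples with $H\neq0$ satisfy $\eta<\eta'\le\eta+2\gamma$, because $\eta_o<a_0$ and $\eta'>b$. By Lemma \ref{kernel}, the integral of $|\dot A|$ over them is $O(\sqrt\gamma)$. They contribute $O(1+\sqrt\gamma\,T_n)$, and $\gamma$ is arbitrary.
\end{proof}

\subsection{The virial identity}
Define the weighted numbers of inversions of a particle by
$$
I_-(x)\triangleq\int_{s'<s}H(x,x')\,d\mu(x'),\qquad I_+(x)\triangleq\int_{s'>s}H(x',x)\,d\mu(x').
$$

\begin{lemma}\label{ident}
We have
$$
\dot{\mathcal W}=-Y_L+\int\Big(v\big(I_--I_++(1-\varsigma)G\big)-G\,\mathcal R\Big)d\mu+\mathcal E,
$$
with $|\mathcal E|\lesssim U^{1/2}\big(\|f(\eta)-f(s)\|_2+\|g(\eta)-g(s)\|_2\big)$.
\end{lemma}

\begin{proof}
On a bounded time interval, cutting $g$ off at sufficiently large labels changes neither $\mathcal W$ nor the final terms below. So we may compute with compactly supported weights.

The functions $\Lambda$ and $\phi$ are symmetric. Against them, $H$ may be replaced by $\frac12\mathsf k(\eta,\eta')$, where $\mathsf k(a,a')=f(\min(a,a'))\,g(\max(a,a'))$ is Lipschitz. Off the hypersurface $\{s=s'\}$ we have
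$$\Lambda-\dot\phi=\dot\theta'+\1_{s>s'}(\dot\theta-\dot\theta').$$
The function $\phi$ is bounded and locally of bounded variation. Its jump from $s<s'$ to $s>s'$ is $\pi-\vartheta$, where $\vartheta\in(0,2\pi)$ represents $\theta-\theta'$. Testing the transport equation of $\mathsf k(\eta,\eta')$ against $\phi$ gives
$$
\iint H\Lambda-\frac d{dt}\iint H\phi=\int G\,\dot\theta\,d\mu+\iint_{s>s'}H(\dot\theta-\dot\theta')+\mathcal E,
$$
where
$$
\mathcal E=\frac12\int_0^\infty\fint\!\!\fint_{s'=s}\mathsf k(\eta,\eta')\,(\vartheta-\pi)\,(\dot s-\dot s')\,d\theta\,d\theta'\,ds .
$$
The double integral over $\{s>s'\}$ equals $-Y_L+\int v(I_--I_+)d\mu$. By Lemma \ref{center}, the terms involving $o$ contribute $-\int G(\Omega+\varsigma v+\mathcal R)d\mu$. This proves the identity.

Since $\vartheta-\pi$ has zero mean in each angle, we may subtract $\mathsf k(s,s)$ from $\mathsf k(\eta,\eta')$ in $\mathcal E$. The bound on $\mathcal E$ follows from $\|\dot s\|_2^2\le2U$.
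\end{proof}

\subsection{Coercivity}
Let $\mathcal Z\triangleq\{2s<F(\eta)\}$ and
$$
N_L\triangleq\int_{4b}^\infty\!\!\int_0^\infty\frac{f(a)X(\sigma,a)}{(1+\sigma)^2}\,da\,d\sigma,\qquad J\triangleq\int_{\mathcal Z}\frac{G}{1+s}\,d\mu .
$$

\begin{lemma}\label{coer}
The following estimates hold uniformly in $L$.
\begin{enumerate}
\item $\displaystyle\int\Big(\frac{I_-^2}{(1+s)^2}+\frac{I_+^2}{(1+s)(1+s+I_+)}\Big)d\mu\lesssim Y_L$.
\item $N_L\lesssim Y_L$.
\item $J\lesssim N_L+P/b$.
\item $\|f(\eta)-f(s)\|_2^2\lesssim N_L+P$ and $\|g(\eta)-g(s)\|_2^2\lesssim P/b^2$.
\item $\pp(S)\lesssim P/S^3$ for $S\le10$, and $\int_{10}^R\pp(S)\,dS\lesssim N_L$ if $L\ge200R$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf(1)} Since $H\le1$, half of the integral defining $I_-(x)$ comes from $s'\le s-I_-/2$. Likewise, half of $I_+(x)$ comes from $s'\ge s+I_+/2$. We conclude by \eqref{twist}.

{\bf(2)} Write $Y_L=\int|\Omega'(\sigma)|\,y(\sigma)\,d\sigma$ with $y(\sigma)=\iint_{s'<\sigma<s}H$, and let $\sigma\ge4b$. If $\eta<\sigma<s$, the set $\{s'<\sigma,\ \eta'>\max(\eta,2b)\}$ has measure at least $(\sigma-\eta)/2$. Since $f$ decreases, this gives $y(\sigma)\ge\frac12\int_0^\sigma fX\,da$. If $s'<\sigma<\eta'$, the integral of $f(\eta)$ over $\{s>\sigma,\ \eta<\eta'\}$ is at least $F(\eta')-F(\sigma)$. This gives $y(\sigma)\ge\int_\sigma^\infty fX\,da$.

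\smallskip
For the other points we write $N_L=\int\mathfrak n\,d\mu$, where $\mathfrak n$ is the integral of $f(a)(1+\sigma)^{-2}$ over $\mathcal T(s,\eta)\cap\{\sigma\ge4b\}$, and we argue pointwise.

{\bf(3)} On $\mathcal Z$ we have $s<\eta/2$. If $b<\eta\le10$, then $\ee\gtrsim\eta^2\ge bF(\eta)$. If $\eta>10$, then $F(\eta)\ge8$ and
$$
\mathfrak n\ge\int_{\max(s,4b)}^{3F(\eta)/4}\frac{F(\eta)-\sigma}{(1+\sigma)^2}\,d\sigma\gtrsim\frac{F(\eta)}{1+s}.
$$

{\bf(4)} The bound for $g$ follows from $|g(\eta)-g(s)|\lesssim|\tw|/b$. For $f$, the region $\max(s,\eta)\le1$ is covered by \eqref{elow}. Elsewhere put $l=\min(s,\eta)$ and $d=\min(|s-\eta|,L-l)$, assuming as we may that $l<L$. Then $|f(\eta)-f(s)|^2\lesssim f(l)d^2/L^2$. The part of $\mathcal T(s,\eta)$ where $\sigma$ and $a$ lie in $[l+d/4,\,l+3d/4]$ has area $d^2/8$. On it $\frac14\le\sigma\le L$ and $f(a)\ge f(l)/16$. Hence $\mathfrak n\gtrsim f(l)d^2/L^2$.

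{\bf(5)} For $S\le10$, the particles counted in $\pp(S)$ have $\ee\gtrsim S^2$. Now take a displaced particle with $10<\eta<31R$. If $s>2\eta$, the region $\eta<a<\sigma<2\eta$ gives $\mathfrak n\gtrsim1$. If $s<\eta/2$, the region $\sigma<3\eta/4<a$ gives $\mathfrak n\gtrsim\eta/(1+s)$. In both cases $\mathfrak n\gtrsim1+\eta/(1+s)$, and we integrate in $S$.
\end{proof}

\subsection{Proof of Proposition \ref{virial}}
We estimate the integral in Lemma \ref{ident}.

\medskip\noindent
$\bullet$ {\bf The terms containing $v$, in the region $s<b/4$.} Here $I_-\le\mu\{s<b/4,\ \eta>b\}\lesssim P/b^2$, and $\int_{s<b/4}|v|\,d\mu\lesssim\delta$. Moreover
$$
|(1-\varsigma)G-I_+|=g(\eta)\Big|\int_{s'<s,\ \eta'<\eta}f(\eta')\,d\mu(x')-\varsigma F(\eta)\Big|\lesssim\frac{s\,G}{a_0}.
$$
If $G\ne0$, then $F(\eta)>b/2$ and the point belongs to $\mathcal Z$. So the contribution of this region is $O(\delta P/b^2+\delta J/a_0)$.

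\medskip\noindent
$\bullet$ {\bf The terms $vI_\pm$, in the region $s\ge b/4$.} Here
$$|v|\lesssim b^{-1/2}(1+s)^{-1/2}|\tu|\qquad\text{and}\qquad|v|\lesssim\frac{\delta}{b(1+s)}.$$
We use the first bound for $I_-$, and for $I_+$ where $I_+\le1+s$. We use the second one where $I_+>1+s$. By Lemma \ref{coer}--(1), the contribution is $O(b^{-1/2}U^{1/2}Y_L^{1/2}+\delta Y_L/b)$.

\medskip\noindent
$\bullet$ {\bf The term $v(1-\varsigma)G$ in the region $s\ge b/4$, and the term $G\mathcal R$.} On $\mathcal Z$ they contribute $O(a_0J)$, by Lemma \ref{center}. Outside $\mathcal Z$, the condition $G\neq0$ forces $s\ge b/4$ and $G\le\min(2s,L)$. There
$$
|v|(1-\varsigma)G+G|\mathcal R|\lesssim\big(\delta+\min(1,L/s)\big)\Pi_0(s/4)+\delta s\int_{s_o\ge s/4}\kappa(o,x)\,d\nu_0(o).
$$
By Lemma \ref{kernel}--(2), the last term has integral $O\big(\delta\int_{s_o\ge b/16}s_o\,d\nu_0\big)$. Denote by $\mathcal P$ the integral of $\Pi_0$ in the statement of the proposition. In view of \eqref{core}, the complement of $\mathcal Z$ contributes $O(\mathcal P+\delta P/(a_0b))$.

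\medskip
By Lemma \ref{coer}, we have $J\lesssim Y_L+P/b$ and $|\mathcal E|\lesssim U^{1/2}(Y_L+P/b^2)^{1/2}$. The choice \eqref{param} and Young's inequality now give
$$
\tfrac12Y_L\le-\dot{\mathcal W}+C\big(b^{-3}U+bP+\mathcal P\big).
$$
We average over $[0,T_n]$ and use Lemma \ref{small} together with $\langle U\rangle\lesssim b^4P$. \qed

\section{Non--existence of non--radial ordered solutions}

We now have all the tools needed to prove Theorems \ref{rigid} and \ref{main}.

\subsection{Proof of Theorem \ref{rigid}}
Put $Y_\star\triangleq\sup_L\langle Y_L\rangle$. It is finite by Proposition \ref{virial} and \eqref{core}. By Lemma \ref{coer}, for every $R>10$,
\begin{equation}\label{pbound}
\Big\langle\int_{10}^R\pp(S)\,dS\Big\rangle\lesssim Y_\star .
\end{equation}
We apply Proposition \ref{excur} to $\nu_0$, for which $\mathsf m\lesssim a_0$, and we integrate over $S\in[b/1616,R]$. Using \eqref{core} and Lemma \ref{coer}--(5), we find
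$$
b^2\Big\langle\int_{b/16}^R\Pi_0\,d\sigma\Big\rangle\lesssim\frac P{\lambda a_0b}+\Big(\frac1\lambda+\frac{a_0}b\Big)\Big(\frac P{b^2}+Y_\star\Big)\lesssim b^3P+b^5Y_\star .
$$
Since $\Pi_0(\sigma)\lesssim1/\sigma$, the range $\sigma>R$ contributes $O(L/R)$ in Proposition \ref{virial}. We let $R\to\infty$ and then take the supremum over $L$. This gives $Y_\star\lesssim bP+b^3Y_\star$, that is,
\begin{equation}\label{Ystar}
Y_\star\lesssim bP .
\end{equation}

Next we estimate $\int_{4b}^RM\,d\sigma$ by means of \eqref{M}. Consider first the pairs $(\sigma,a)$ with $\sigma\le101\max(a,10)$. For them $B(a)\lesssim(1+\sigma)^{-2}$, and $X\le\sigma\le R$. They contribute at most $CN_L+CR^2e^{-cL}$, and $L$ is arbitrary. So their averaged contribution is $O(Y_\star)$.

The other pairs contribute at most $101\int_{10}^R\Pi^S(101S)\,dS$, where
$$\Pi^S(\sigma)\triangleq\int_{\eta<S,\ s>\sigma}\omega\,d\mu .$$
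We apply Proposition \ref{excur} to the probability measure proportional to $\omega\1_{\eta<S}\,d\mu$. The third bound in \eqref{elow} gives
$$
\int_{10}^\infty\Pi^S(7S)\,dS\le\int_{s>7\max(\eta,10)}s\,\omega\,d\mu\lesssim P .
$$
With \eqref{pbound} and \eqref{Ystar}, we conclude that
$$
\Big\langle\int_{4b}^RM\,d\sigma\Big\rangle\lesssim Y_\star+P/\lambda\lesssim bP,
$$
uniformly in $R$.

By \eqref{T}, the quantity $\int_R^\infty M\,d\sigma\le\int_{s>R}s\,\omega\,d\mu$ tends to zero as $R\to\infty$, uniformly in time. Finally, $\Omega(0)-\Omega(\sigma)\lesssim b$ for $\sigma\le4b$. Averaging the conserved quantity $P_\star$ gives $P_\star\lesssim bP+\langle U\rangle\lesssim bP$. Since $b$ is a fixed positive power of $P$, the theorem follows. \qed

\subsection{Confinement of solutions with bounded gradient}

\begin{proposition}\label{confine}
If $\sup_{t\ge0}\|\nabla\omega(t)\|_{L^p}<\infty$ for some $p\in[1,\infty]$, then \eqref{T} and \eqref{H} hold.
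\end{proposition}

\begin{proof}
Here constants may depend on the solution. By the coarea formula, for every $a\geq1$ and $t\geq0$ there is a level curve in $\{a<\eta(t)<a+1\}$ of length $O(1/\bo(a))$. We claim that, for $0\le\gamma\le2$,
\begin{equation}\label{boot}
\sup_{t\geq0}\omega(t,x)\lesssim(1+|x|)^{-\gamma}\quad\Longrightarrow\quad\sup_{t\geq0}\omega(t,x)\lesssim(1+|x|)^{-\frac34(2+\frac\gamma2)} .
\end{equation}

Let $x$ be a particle at a large distance $R$ at time $t_0$, and put $a=\max(\eta,1)$. We may assume that $\bo(a)\ge R^{-3}$, so that $a\lesssim\log R$. Let $I=[t_0,t_0+\tau]$ with $\tau=cR^{2+\gamma/2}$. Let $Q$ be the set of particles $x'$ with $\eta'>a+2$ that visit $\{s<2a+4\}$ during $I$. By Lemma \ref{stab}--(2), $|\dot s|\lesssim(1+|x|)^{-\gamma/2}$ for every particle. If $c$ is small, then during $I$ the particle $x$ stays outside the disc of radius $R/2$, and $Q$ stays inside it.

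A particle of $Q$ either starts in $\{s\le2\sqrt\tau\}$ or crosses the ring $\{\sqrt\tau<s<2\sqrt\tau\}$. By Lemma \ref{stab}--(3), the integral of $|\dot s|$ over this ring is $O(1)$ at each time. Hence $\mu(Q)\lesssim\sqrt\tau$.

At each time of $I$, the part of $Q$ lying in $\{s<2a+4\}$ has measure at least $a+2$, so $\int_Q\Omega\,d\mu\gtrsim1$. By Lemma \ref{center},
$$
\int_Q\int[\arg(z_o-z')]\,d\nu_0(o)\,d\mu(x')\ge c\tau-C\mu(Q).
$$
On the other hand, for $x'\in Q$ we have $[\arg(z-z')]=[\theta]+O(1)=O(1+\tau/R^2)$. Since $\mu(Q)\lesssim\sqrt\tau\ll R^2$, it follows that
$$
\tau\lesssim\int_Q\int\big|[A(o,x,x')]\big|\,d\nu_0(o)\,d\mu(x').
$$
At each end of $I$, join $o$ to $x$ by two $z$-segments and an arc of the short level curve. Lemma \ref{kernel}--(4) bounds the right-hand side by $C\mu(Q)+C\mu(Q)^{1/2}/\bo(a)$. Therefore $\bo(a)\lesssim\tau^{-3/4}$, which proves \eqref{boot}.

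Starting from $\gamma=0$, we obtain the exponents $3/2$ and then $33/16$. Hence each $D_a(t)$ stays in a fixed disc, and \eqref{H} follows from the coarea formula. Also $|x|^2\omega\lesssim\omega^{1/33}\lesssim(1+|x|)^{-1/32}\omega^{1/66}$. Since $\int\omega^{1/66}d\mu$ is finite and conserved, \eqref{T} holds.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We first check that $\omega_0$ is admissible and violates the conclusion of Theorem \ref{rigid}.

\medskip\noindent
$\bullet$ {\bf Admissibility.} Let $x_*$ be the minimum point of $V$. In polar coordinates centered at $x_*$, write the curve $\{V=l\}$ as $r=r(l,\theta)$. The function $\mathsf A(l)=\mu\{V<l\}$ satisfies
$$
\mathsf A'(l)=\fint\frac r{\partial_rV}\,d\theta,\qquad\frac{\partial_rV}r=\int_0^1\partial_r^2V(\sigma r,\theta)\,d\sigma\in[K^{-1},K].
$$
The last expression is Lipschitz in $r$, and $r^2$ is Lipschitz in $l$. So $\mathsf A'$ is $\frac12$-H\"older. Since $\bo(\mathsf A(l))=e^{-l}$, the datum is $K'$-admissible with $K'$ depending only on $K$. Let $\beta$ be the exponent given by Theorem \ref{rigid} for $K'$, and fix $k\ge\max(3,2/\beta)$. As $\omega_0$ is not radial, $P>0$.

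\medskip\noindent
$\bullet$ {\bf Lower bound for $P_\star$.} We work at $t=0$. The function $\tw$ is uniformly Lipschitz and small in $L^2$. Hence $\omega_0(0)$ is close to $1$, and $|x_*|$ is small with $\varepsilon$. We have $x\cdot\nabla V\ge0$ when $|x-x_*|\ge K^2|x_*|$. In the small disc $|x|\le(K^2+1)|x_*|$ we have $\Delta\omega_0=(|\nabla V|^2-\Delta V)\omega_0<0$. Therefore the circular mean $\omega^\circ$ of $\omega_0$ is nonincreasing in $|x|$.

Symmetric decreasing rearrangement is a contraction in $L^2$ \cite[Theorem 3.5]{LL}. Hence $\|\omega_0^*-\omega^\circ\|_2\le\|\omega_0-\omega^\circ\|_2$. Since $\|\omega_0\|_{H^k}\lesssim1$, interpolation between $\dot H^{-1}$ and $\dot H^k$ gives
$$
\|\tw\|_2^2\le4\|\omega_0-\omega^\circ\|_2^2\lesssim\|\tu\|_2^{\frac{2k}{k+1}}\lesssim P_\star^{\frac k{k+1}} .
$$
Because $B\gtrsim1$ on $[0,1]$, the set of $\sigma\le1$ lying between $s$ and $\eta$ has length $O(|\tw|)$. Thus $\int_0^1M\,d\sigma\lesssim\|\tw\|_2^2$. Clearly $\int_1^\infty M\,d\sigma\lesssim P_\star\lesssim1$. We deduce that $P\lesssim P_\star^{k/(k+1)}$, and so $P_\star>P^{1+\beta}$ if $\varepsilon$ is small.

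By Theorem \ref{rigid}, the properties \eqref{T} and \eqref{H} cannot both hold. We can now conclude.

\medskip\noindent
{\bf(1)} This follows from Proposition \ref{confine}.

\medskip\noindent
{\bf(2)} It suffices to derive \eqref{H} from the failure of any of the three conclusions along a sequence $T_n\to\infty$. Fix $0<a<a'$. Conservation of angular momentum bounds $\int_{D_{a'}(t)}(1+|x|)^2dx$ uniformly in time. The coarea formula then gives $\ell_t(a,a')\le C_{a,a'}\|\nabla\omega(t)\|_{L^2}$, which settles the first conclusion.

For the other two, let $w_n$ be the mollification of $\omega(T_n)$ at a scale $r_n$ such that
$$\|w_n-\omega(T_n)\|_\infty\le\tfrac14\big(\bo(a)-\bo(a')\big).$$
If $\|\omega(T_n)\|_{\mathscr C^\gamma}=o(T_n^\gamma)$, we can take $1/r_n=o(T_n)$. If $\omega(T_n)$ converges uniformly, the sequence is equicontinuous and we can take $r_n$ constant. For a regular value in the middle third of $[\bo(a'),\bo(a)]$, the level set of $w_n$ lies in $\{a<\eta<a'\}$ and separates the two boundary curves of this ring. One of its components therefore surrounds $D_a$. Since $|\nabla w_n|\lesssim1/r_n$, Sard's theorem and the coarea formula give $\ell_{T_n}(a,a')\le C_{a,a'}/r_n=o(T_n)$.

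\medskip\noindent
{\bf(3)} A relatively compact orbit would satisfy \eqref{T} and contain a uniformly convergent sequence $\omega(t_n)$ with $t_n\to\infty$. This contradicts (2). \qed

\end{document}
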